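\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\sD}{\mathsf D}
\newcommand{\sR}{\mathsf R}
\newcommand{\su}{\mathsf u}
\newcommand{\sy}{\mathsf y}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dS}{\delta_\Sigma}
\newcommand{\Zt}{Z_{\mathrm{tan}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Cof}{Cof}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
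\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Long-time stability of elastic shock fronts]{Long-time nonlinear stability of shock fronts for compressible hyperelastic materials of Hadamard type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L67, 35B40, 35Q74, 74J40}
\keywords{Hyperelastic shocks, asymptotic stability, null condition, almost global existence, Lopatinski\u{\i} determinant.}

\begin{abstract}
We study the long-time behavior of planar Lax shocks of arbitrary amplitude in three-dimensional compressible Hadamard materials, under the uniform Lopatinski\u{\i} condition. A smooth, compactly supported disturbance of size $\ep$ is shown to decay like $1/t$ up to time $\exp(c/\ep)$, while the front stays smooth and flattens. If the state behind the shock satisfies the null condition, this holds for all time and the shock is asymptotically stable. If it does not, the decay estimate fails for some disturbances before time $\exp(C/\ep)$. There is no viscosity, and no symmetry is assumed of the disturbance or of the prestrain.
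\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the fate of a planar shock wave in an elastic solid long after it has been disturbed. For inviscid shocks in several dimensions the word \emph{stability} has two meanings. In the physics literature \cite{Dy,Er} it refers to the behavior of ripples on the front for large times, and it is decided by a linear computation. In the nonlinear theory of Majda \cite{M1,M2} and M\'etivier \cite{Me1} it means persistence: under the \emph{uniform Lopatinski\u{\i} condition}, a slightly curved front separating smooth states survives for a while. For a disturbance of size $\ep$, the energy method behind that theory reaches times of order $1/\ep$. It does not say whether the disturbance dies out. The construction of global shock front solutions is one of the problems raised by Majda \cite[\S 4.6]{M3}.

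The answers that we know of rely on dissipation or on a scalar structure. Planar \emph{viscous} shocks have a well developed theory of asymptotic stability (see \cite{Zu} and, recently, \cite{HX}). Inviscid shocks of scalar equations are treated by Serre \cite{Se} and, with a damping source, by Duch\^ene and Rodrigues \cite{DR}. For potential flow, which is governed by one quasilinear wave equation, global shock solutions were obtained in some domains by Godin \cite{Go}. Ginsberg and Rodnianski \cite{GR} proved, for the same model, the global stability of a decaying, nearly spherical pair of shocks in three dimensions. Potential flow has a single wave speed and keeps only part of the Rankine--Hugoniot conditions of gas dynamics.

In elasticity the two halves of the problem have been studied separately. Small \emph{smooth} waves in an isotropic solid filling $\R^3$ exist up to time $\exp(c/\ep)$ \cite{J2,KS}. They may blow up afterwards \cite{J1}, and they are global under a null condition \cite{Ag,Si}. For \emph{shocks}, Corli \cite{Co} placed the equations within Majda's theory. Plaza and Vallejo \cite{PV} computed the Lopatinski\u{\i} determinant of shocks of arbitrary amplitude in Hadamard materials and decided which of them are uniformly stable. Related criteria are found in \cite{MTT,ST}, and for phase boundaries in \cite{FMPV}. The nonlinear consequences drawn from these criteria are local in time.

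We consider the materials of \cite{PV} in the physical dimension three. Their stored energy is
\begin{equation}\label{W}
W(U)=\frac\mu2\operatorname{tr}(U^\top U)+h(J),\qquad J=\det U>0,\quad \mu>0,
\end{equation}
and we assume only that
\begin{equation}\label{H1}\tag{H$_1$}
h\in C^\infty((0,\infty)),
\end{equation}
\begin{equation}\label{H2}\tag{H$_2$}
h''(J)>0\quad\text{for all }J>0.
\end{equation}
Shear waves in these materials are linearly degenerate. The null condition at a state with volume ratio $J$ therefore reads $h'''(J)=0$. Our main result (see Theorem \ref{main} for the precise statement) is the following.

\begin{mainthm}
In a material satisfying \eqref{H1} and \eqref{H2}, consider a uniformly stable planar Lax shock of any amplitude, with volume ratio $J^+$ behind it. Disturb the front and the motion behind it by a smooth, compactly supported amount of size $\ep\ll1$. Up to time $\exp(c/\ep)$ the solution is smooth on both sides of one smooth front, the disturbances of strain and velocity are $O(\ep/t)$, and the displacement of the front decays. If $h'''(J^+)=0$, this holds for all time. If $h'''(J^+)\ne0$, the time scale $\exp(c/\ep)$ is optimal for the decay estimate.
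\end{mainthm}

To our knowledge, this is the first theorem on the asymptotic stability of a planar shock for an inviscid, undamped system with several wave speeds in three dimensions. Three features of the problem shape the proof. The shear and longitudinal cones and the front have no rotations in common, so only translations and the scaling field can be commuted with the equations. The front meets the longitudinal cone along glancing rays, where the Lopatinski\u{\i} determinant has a square root singularity. Finally, the front converts longitudinal waves into shear waves, which then cross the region between the cones.

In section \S\ref{secshock} we reduce the problem to a half-space. In section \S\ref{seclin} we rewrite it as a whole-space problem with a source on the front, which the Lopatinski\u{\i} determinant determines. Decay is deduced from pointwise bounds on Fourier transforms and from the scaling field, an idea due to Klainerman and Wang \cite{KW} for cubic semilinear systems (see also \cite{An}). For our quadratic terms such bounds are critical, and we control them through $L^2$ norms of the solution \emph{on hyperplanes}. Section \S\ref{secenergy} sets up the bootstrap argument and shows that the solution decays faster than $1/t$ at the front. In section \S\ref{seccones} we show that the solution is almost a plane wave near the two cones. We also show that diffraction is negligible, even along glancing rays, so that the longitudinal wave obeys the Burgers equation familiar from the Cauchy problem \cite{Ho}. Section \S\ref{secstab} closes the argument and gives applications, and section \S\ref{secdisc} contains final remarks. The local theory that we quote is stated in Appendix \ref{app}.

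\subsection*{On notation}
Points of $\R^4$ are $X=(t,x)$, covectors are $\zeta=(\tau,\xi)$, and $\hat f(\zeta)=\int e^{-\ii\zeta\cdot X}f\,dX$. We write $\jb{a}=(1+|a|^2)^{1/2}$ and $\jump{f}=f^+-f^-$. The symbol $\pa$ denotes space-time derivatives, and $S=t\pa_t+x\cdot\nabla$. We write $Z^j$ for any product of \emph{at most} $j$ of the fields $\pa,S$, and norms of $Z^jf$ are summed over all such products. In $\Zt^j$ only fields tangent to the planar front are used. The letter $j$ always denotes a \emph{moderate} order, that is, one bounded by an absolute constant which suffices for the finitely many uses below. The letter $R$ ranges over dyadic numbers $\geq1$, and $\chi_R(t)$ is a dyadic partition of unity on $t\ge1$.

\section{Shock fronts and the perturbation equations}\label{secshock}

\subsection{Classical shock fronts}

A motion $y(t,x)\in\R^3$, with deformation gradient $U=\nabla y$ and velocity $v=y_t$, obeys
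\begin{equation}\label{elasto}
y_{tt}=\Div\sigma(\nabla y),\qquad \sigma(U)=\mu U+h'(J)\Cof U,
\end{equation}
in the sense of distributions. As in \cite[\S3]{PV}, a planar shock consists of two affine motions $y^\pm$, valid in $\pm z>0$, where
\[
z=x_1-st,\qquad y^+-y^-=az,\qquad a=\alpha Ve_1,\qquad V=\Cof U^+,\qquad s^2=\mu+\jump{h'}/\alpha
\]
and $\alpha\neq0$. The acoustic tensor at $U^+$ has the eigenvalues
\[
\kappa_1(\xi)=\mu|\xi|^2,\qquad \kappa_2(\xi)=\mu|\xi|^2+h''(J^+)|V\xi|^2 ,
\]
with eigenspaces $(V\xi)^\perp$ (shear waves) and $\R V\xi$ (longitudinal waves). Up to a reflection, a Lax shock is one for which
\begin{equation}\label{Lax}
s<0,\qquad \mu<\mu+h''(J^-)|Ve_1|^2<s^2<\kappa_2(e_1).
\end{equation}
Thus $y^-$ is the motion ahead of the shock. Put $\Sigma=\{z=0\}$ and $\cD=\{z>0\}$. Let $\one$ be the indicator function of $\cD$, and let $\dS=\delta(z)$. For $m=1,2$ let $r_m(x)$ be the norm dual to $\sqrt{\kappa_m}$, and set
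\[
\Box_m=\pa_t^2-\kappa_m(\nabla),\qquad q_m=t-r_m(x),\qquad \cK=\{q_2\ge0\}.
\]
Apart from its vertex, the shear cone $\{q_1=0\}$ lies in the interior of $\cK$ and, by \eqref{Lax}, in $\cD$. The plane $\Sigma$ meets the interior of $\cK$.

\begin{defin}\label{defdata}
Fix a ball centered on the initial planar front, and a large integer $N$. A \emph{disturbance of size $\ep$} is a set of initial data for \eqref{elasto} with the following properties. It agrees with the planar shock outside the ball. The motion is continuous, agrees with $(y^-,v^-)$ ahead of a smooth front which is a graph over the planar one, and is smooth up to the front behind it. The compatibility conditions of \cite{M2} hold to all orders. The displacement of the front, and $(U-U^+,v-v^+)$ behind it, have $H^{N+2}$ norm at most $\ep$.
\end{defin}

Compatibility is automatic for disturbances supported away from the front. For disturbances ahead of the front, see Remark \ref{ahead}. We place the origin at a suitable point of $\Sigma$ in the distant past and dilate. After this, the initial time is $t=1$ and the closed ball lies in the interior of $\cK$.

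\subsection{Reduction to a half-space}

Write $y=y^++w$ behind the front $x_1=st+\varphi(t,x_2,x_3)$. Continuity of $y$ means that $w=-a\varphi$ on the front. Let $\ell=a/|a|^2$. As long as $\pa w$ is small, the partial hodograph map $x_1\mapsto x_1+\ell\cdot w$ (cf.\ \cite{MT}) sends the region behind the front onto $\cD$. We work in the new coordinates, keep their names, and set
\[
u=\pa w,\qquad \sD=V\nabla,\qquad p=\sD\cdot w,\qquad Lw=w_{tt}-\mu\Delta w-h''(J^+)\sD p .
\]
The old derivatives are $\pa_\alpha+(1-\ell\cdot\pa_1w)^{-1}(\ell\cdot\pa_\alpha w)\pa_1$. Hence $\su=(U-U^+,v-v^+)$ is a smooth function of $u$, with $\su=u+O(|u|^2)$. The equations and the Rankine--Hugoniot conditions become
\begin{equation}\label{ibvp}
\begin{gathered}
Lw=F\quad\text{in }\cD,\\
w=-a\varphi,\qquad -sw_t-D\sigma(U^+)[\nabla w]e_1=\varphi_t\jump v-\sum_{i=2,3}\varphi_{x_i}\jump\sigma e_i+H\quad\text{on }\Sigma .
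\end{gathered}
\end{equation}
Here $F=F(u,\pa u)=O(|u||\pa u|)$ is linear in $\pa u$, and $H=H(u)=O(|u|^2)$.

\begin{lemma}[null structure]\label{lemnull}
There holds
\[
F=\tfrac12h'''(J^+)\,\sD(p^2)+B(u,\pa u)+O(|u|^2|\pa u|),
\]
where $B$ is bilinear and $B(b\otimes\zeta,\,b'\otimes\zeta\otimes\zeta)=0$ whenever $\zeta$ is real and $b,b'\in\ker L(\zeta)$.
\end{lemma}

\begin{proof}
We evaluate the quadratic part of $F$ on a plane wave $w=f(\zeta\cdot X)$ with values in $\ker L(\zeta)$. In the old coordinates, $\Div\sigma=\mu\Delta y+(\Cof U)\nabla h'(J)$. Since $\nabla w=f'\otimes\xi$, we have $J=J^++p$ and $(\Cof U)\xi=V\xi$. So the last term equals $\sD h'(J^++p)$, whose quadratic part is $\frac12h'''(J^+)\sD(p^2)$. The change of coordinates contributes the quadratic terms $(\ell\cdot w)\pa_1Lw-L((\ell\cdot w)\pa_1w)$. Both vanish, because $(\ell\cdot w)\pa_1w$ is a plane wave of the same kind. Finally, $f'$ and $f''$ are arbitrary at a point.
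\end{proof}

The next lemma is linear: $F$ and $H$ may be arbitrary. We write $\pa\varphi$ for the gradient of $\varphi$ along $\Sigma$.

\begin{lemma}\label{lemid}
Let $(w,\varphi)$ solve \eqref{ibvp}, and put $\sR=D\sigma(U^+)[\,\jump U\,]-\jump\sigma$. Then:
\begin{itemize}
\item[(a)] $L(\one w)=\one F+H\dS+\Div(\sR\,\varphi\,\dS)$;
\item[(b)] $L(\one Z^ju)$ is a constant-coefficient combination of the terms $\pa(\one Z^jF)$ and $\pa(Z^ju\,\dS)$;
\item[(c)] on $\Sigma$, $Z^ju$ is a constant-coefficient combination of $\Zt^j\pa\varphi$, $\Zt^jH$ and $Z^jF$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $L=A^{\alpha\gamma}\pa_\alpha\pa_\gamma$, where $A^{0\gamma}\pa_\gamma w=w_t$ and $A^{i\gamma}\pa_\gamma w=-D\sigma(U^+)[\nabla w]e_i$. With $\nu=dz$,
\[
L(\one w)=\one F+\nu_\alpha A^{\alpha\gamma}\pa_\gamma w\,\dS-\pa_t(\jump v\varphi\dS)+\Div\big(D\sigma(U^+)[\,\jump U\,]\varphi\dS\big).
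\]
By \eqref{ibvp} and the relation $s\jump v+\jump\sigma e_1=0$, the second term equals $H\dS+\pa_t(\jump v\varphi\dS)-\Div(\jump\sigma\varphi\dS)$. This gives (a). For $j=0$, (b) is the identity
\[
L(\one\pa_\lambda w)=\pa_\lambda\big(\one F+\nu_\alpha A^{\alpha\gamma}\pa_\gamma w\,\dS\big)+\pa_\alpha\big(A^{\alpha\gamma}(\nu_\gamma\pa_\lambda w-\nu_\lambda\pa_\gamma w)\dS\big).
\]
The general case follows from $\pa S=(S+1)\pa$. For (c), note that $L(\nu)$ is invertible by \eqref{Lax}. Hence the boundary conditions determine the first normal derivative of $w$, and the equation determines the higher ones.
\end{proof}

\section{Normal modes analysis and linear estimates}\label{seclin}

\subsection{The Lopatinski\u{\i} determinant}

Choose linear coordinates $X=(Y,n)$, $Y=(Y_0,Y')\in\R^{1+2}$, in which $n$ is a positive multiple of $z$, $\Box_2$ is the standard wave operator, and $\cK=\{Y_0\ge(|Y'|^2+n^2)^{1/2}\}$. Write $\zeta\cdot X=\eta\cdot Y+kn$, so that $\eta$ is the restriction of $\zeta$ to $\Sigma$. On the tube $-\Im\eta_0>|\Im\eta'|$ let $k(\eta)$ be the square root of $\eta_0^2-\eta'\cdot\eta'$ with negative imaginary part. It is holomorphic and extends continuously to real $\eta$. There it is either real, with the sign of $\eta_0$, or equal to $-\ii|k|$. Put
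\begin{equation}\label{Delta}
\zeta(\eta)=(\eta,k(\eta))=(\tau,\xi),\qquad \varDelta(\eta)=V\xi\cdot\sR\,\xi .
\end{equation}

\begin{defin}
The shock is \emph{uniformly stable} if $\varDelta(\eta)\ne0$ for every $\eta\neq0$ whose imaginary part is a nonpositive multiple of $dt|_\Sigma$.
\end{defin}

This is the uniform Lopatinski\u{\i} condition. Indeed, $\ii\varDelta$ is the stability function of \cite[(5.1)]{PV}, as one sees from $s^2\jump Ue_1=\jump\sigma e_1$. Majda's determinant has the additional factor $\ii\tau$, which does not vanish: $\tau=0$ would force $\xi$ to be real and $\kappa_2(\xi)=0$. \emph{Uniform stability is assumed from now on.}

\begin{lemma}\label{lemfront}
Suppose that $L(\one w)=G+\Div(\sR\varphi\dS)$, where $w$, $\varphi$ and $G$ belong to Sobolev spaces and are supported in $\overline\cD$ and in a bounded time interval. Then
\begin{equation}\label{front}
\widehat{\pa\varphi}(\eta)=\mathsf m(\eta)\,\hat G(\zeta(\eta)),\qquad \mathsf m(\eta)=-\frac{\eta\otimes V\xi}{\varDelta(\eta)} .
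\end{equation}
The resulting map $G\mapsto(\varphi,\one w)$ loses finitely many derivatives on bounded time intervals. It is causal: its value is supported in $\operatorname{supp}G+\cK$.
\end{lemma}

\begin{proof}
Test the equation with $e^{-\ii\zeta(\eta)\cdot X}V\xi$, which decays in $\cD$ and is annihilated by $L$. This gives $\varDelta\hat\varphi=\ii V\xi\cdot\hat G$, and hence \eqref{front}.

Next, $\varDelta$ has no zeros in the tube. To see this, let $\vartheta$ be future timelike and let $\eta$ be real and not parallel to $\vartheta$. The function $\lambda\mapsto\varDelta(\eta+\lambda\vartheta)$ on $\Im\lambda\le0$ has no real zeros, and it behaves like $\varDelta(\lambda\vartheta)=\lambda^2\varDelta(\vartheta)\neq0$ at infinity. Its number of zeros is therefore constant on the connected set of such pairs. That number is zero for $\vartheta=dt|_\Sigma$.

By homogeneity, $|\varDelta|\gtrsim|\eta|^2$ when $-\Im\eta$ stays in a closed subcone. The Paley--Wiener--Schwartz theorem shows that $V\xi/\varDelta$ is the transform of a distribution supported in $\{Y_0\ge|Y'|\}$. Moreover, $e^{-\ii kn}$ is a multiple of the transform in $Y$ of the normal derivative of the retarded fundamental solution of $\Box_2$. So $G\mapsto\varphi$ is causal. The retarded fundamental solution $E$ of $L$ is supported in $\cK$, and the claim for $\one w$ follows.
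\end{proof}

For linear problems, the absence of signals faster than the interior waves is a general consequence of the uniform Lopatinski\u{\i} condition \cite{Me2}. We need the nonlinear version.

\begin{lemma}\label{lemsupp}
A solution of \eqref{ibvp} of class $H^\infty$ on $1\le t\le T$ which arises from a disturbance is supported in $\cK$.
\end{lemma}

\begin{proof}
Let $\psi$ be a linear function, positive on $\cK\setminus0$, with $d\psi,dt,dz$ independent. For $c\le0$ put $O_c=\{t<T,\ \psi<c,\ z>0\}$. These Lipschitz domains are translates of each other. Extended by zero for $t<1$, $w$ belongs to $H^\infty(O_0)$. The sources created by cutting off at $t=1$ lie in $\cK$ and do not influence $O_c$. Let $e(c)=\|w\|_{H^5(O_c)}$. By Lemma \ref{lemfront}, some negative Sobolev norm of $w$ on $O_c$ is bounded by the $L^2$ norms of $F$ and $H$ on $\overline{O_c}$, and hence by $Ce(c)^2$. Interpolation with a high norm gives $e(c)\le Ce(c)^{3/2}$, with $C$ independent of $c$. Since $e$ is continuous and tends to zero as $c\to-\infty$, it vanishes. Now vary $\psi$.
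\end{proof}

\subsection{Radiation from a localized source}

We use two norms. With the first supremum taken over affine hyperplanes $\Pi\subset\R^4$ and the second over real $\zeta$, let
\[
\|f\|_{\cP(T)}=\sup_\Pi\int_{\Pi\cap\cK\cap\{T/2\le t\le T\}}|f|,\qquad [G]=\sup_\zeta\,|\eta|^{5/4}\jb\zeta^{-2}|\hat G(\zeta)| .
\]
A plane in $\R^3$ meets a spherical shell of radius $O(T)$ and width $\varrho$ in a set of area $O(T\varrho)$. This gives the first of the following bounds, and Fubini's theorem gives the second:
\begin{equation}\label{slab}
\big\|1_{\{|q_m|\le\varrho\}}\big\|_{\cP(T)}\lesssim T^2\varrho,\qquad
\int_{\cK\cap\{T/2\le t\le T\}}\jb{\zeta\cdot X}^{-2}|f|\lesssim\frac{\|f\|_{\cP(T)}}{|\Re\zeta|}.
\end{equation}
Let $G$ be a compactly supported density on $\cD$ or on $\Sigma$, and let $\Im\zeta\cdot X\le0$ on its support. Since $(1-S)e^{-\ii\zeta\cdot X}=(1+\ii\zeta\cdot X)e^{-\ii\zeta\cdot X}$ and $S$ is tangent to $\Sigma$, integration by parts yields
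\begin{equation}\label{ibp}
|\hat G(\zeta)|\lesssim\sum_{i\le j}\int\jb{\zeta\cdot X}^{-j}|S^iG| .
\end{equation}
We also use \eqref{ibp} for inverse transforms, with $S$ replaced by the radial derivative in frequency. Convolution with a Schwartz approximate identity preserves upper bounds by $|\eta|^{-1}$ or by $|\eta|^{-5/4}$. In particular, $[b(X/R)G]\lesssim[G]$ for $b\in C_c^\infty$.

For a test function $\phi$ supported in the unit ball, we write $\phi_\lambda=\lambda^4\phi(\lambda\,\cdot)$.

\begin{lemma}\label{lemrad}
Let $G$ be supported in $\cK\cap\{t\sim R\}$, with $[S^iG]\le1$ for $i\le3$. Let $R\lesssim T$, $T^{-1/2}\le\lambda\le T$ and $f=\phi_\lambda*\pa E*G$. Then, on $\cK\cap\{T/2\le t\le T\}$,
\begin{itemize}
\item[(a)] $|f|\lesssim\lambda^{3/4}\jb\lambda^2\,T^{-1}\log(2+R)$;
\item[(b)] $\||f|^2\|_{\cP(T)}^{1/2}\lesssim\jb\lambda^3\log^2(2+T)$;
\item[(c)] $|f|\lesssim\jb\lambda^3\,T^{-1}(1+R^2/T)\big(\jb{q_1}^{-3/4}+\jb{q_2}^{-3/4}\big)$ if $R\ll T$.
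\end{itemize}
\end{lemma}

\begin{proof}
The kernel $\pa E$ is a sum of retarded half-wave propagators with phases $\pm t\sqrt{\kappa_m(\xi)}$, times smooth multipliers of degree zero. We treat one term and change spatial variables so that the phase is $t|\xi|$. The propagator may be cut off smoothly to times $\lesssim T$, and to times $\sim T$ if $R\ll T$. Its symbol becomes $K(\tau-|\xi|)$, where $K(\varsigma)$ and its $\varsigma\pa_\varsigma$ derivatives are $O(T\jb{T\varsigma}^{-1})$. They are $O(T\jb{T\varsigma}^{-2})$ if $R\ll T$. We use the letter $K$ for these majorants too. Then $\hat f$ and two of its radial derivatives are bounded by
\[
K(\tau-|\xi|)\,|\eta|^{-5/4}\,\varpi(|\zeta|),\qquad \varpi(\rho)=\jb\lambda^2\jb{\rho/\lambda}^{-10}.
\]
Since $\Sigma$ is noncharacteristic, $|\eta|\sim|\xi|$ in a \emph{near region} $|\tau-|\xi||\le c|\xi|$. In the complementary \emph{far region} we have $K\lesssim|\zeta|^{-1}$ and $|\eta|\gtrsim|\xi'|$, where $\xi'\in\R^2$ is the part of $\xi$ along the front.

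(a) By \eqref{ibp}, $|f|\lesssim\int\jb{\zeta\cdot X}^{-2}K|\eta|^{-5/4}\varpi\,d\zeta$. In the near region, the average of $\jb{\tau t+\xi\cdot x}^{-2}$ over the directions of $\xi$ is $O(1/(T|\xi|))$. This is clear for $|x|\le t/4$. Otherwise it holds because $\xi\cdot x$ is uniformly distributed on an interval of length $\sim T|\xi|$. The integral of $K$ in $\tau$ is $O(1)$ if $R\ll T$, and $O(\log(2+T|\xi|))$ otherwise. In the far region we integrate in $\tau$ first, which gives a factor $1/T$. In both cases it remains to note that $\int|\xi|^{-1}|\xi'|^{-5/4}\varpi\,d\xi\lesssim\lambda^{3/4}\jb\lambda^2$.

(b) Restrict to a dyadic shell $|\zeta|\sim\rho$. The $L^2$ norm of the far part on a hyperplane is $\lesssim\rho^{1/2}\|\hat f\|_{L^2}\lesssim\rho^{1/4}\varpi(\rho)$. The near part is a superposition, of total mass $O(\log(2+T\rho))$, of waves $e^{\ii\varsigma t}e^{\ii t|D|}f_\varsigma$ with $|\hat f_\varsigma|\lesssim\rho^{-5/4}\varpi(\rho)$. So it suffices to prove, for $f_0$ with frequencies $|\xi|\sim\rho$, that
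\[
\int_{\Pi\cap\{|X|\lesssim T\}}|e^{\ii t|D|}f_0|^2\lesssim\rho^3\log(2+T\rho)\,\|\hat f_0\|_\infty^2 .
\]
By scaling let $\rho=1$. Insert a smooth cutoff and expand the square. The integral is at most $C\|\hat f_0\|_\infty^2\iint T^3\jb{T\zeta|_\Pi}^{-5}d\xi^1d\xi^2$, where $\zeta=(|\xi^1|-|\xi^2|,\xi^1-\xi^2)$. For fixed $\xi=\xi^1-\xi^2$, bipolar coordinates $\rho_i=|\xi^i|$ give $d\xi^2=2\pi\rho_1\rho_2\,d\rho_1d\rho_2/|\xi|$. Thus $\zeta$ is distributed on a bounded set with density $O(1/|\zeta|)$. Integrating first in the direction normal to $\Pi$ gives the logarithm.

(c) Near time $T$, $f$ is a free wave. By the proof of (a), a free wave at frequency $\rho$ is $O(a\rho^2/T)$ if its amplitude and two radial derivatives are $O(a)$. So the dyadic pieces of $f$ satisfy $|f_\rho|\lesssim\rho^{3/4}\varpi(\rho)/T$. Write $f_\rho=\Delta f'$ with $f'$ a free wave, and use the identity (cf.\ \cite{KS})
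\[
(t^2-r^2)\Delta f'=(t\pa_t-r\pa_r)(S-1)f'-2r\pa_rf'-\Delta_\omega f',
\]
where $r=|x|$ and $\Delta_\omega$ is the Laplacian of the unit sphere. Multiplication of $G$ by $X$ costs a factor $R$, so $\Delta_\omega$ costs $(1+R\rho)^2$ in the amplitude. With $q=t-r$, we get for $\rho\ge1/|q|$
\[
|q||f_\rho|\lesssim\rho^{3/4}\varpi(\rho)\,T^{-1}(\rho^{-1}+R^2/T).
\]
Use this bound for $\rho\ge1/|q|$ and the previous one for $\rho<1/|q|$, and sum.
\end{proof}

\section{Energy estimates and decay at the front}\label{secenergy}

\subsection{The bootstrap assumptions}

The proof produces absolute exponents $c_0>c_1>c_2>c_3>0$. We fix further absolute constants in the order
\[
\beta\ll c_3,\qquad \theta\ll\beta,\qquad \delta\ll\beta\theta,\qquad N\gg1/\delta .
\]
Let $M=A\ep$, where $A$ is large and $\ep$ is then so small that $M^2\le\ep^{3/2}$. Implicit constants never depend on $A$, on $\ep$ or on the time. For quantities at times $t\sim T$, the relation $f\lessapprox g$ means that $f\lesssim T^{C\delta}g$ with an absolute $C$.

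Let $\chi_{\rm off}$ be a continuous function of $t^{-\beta}\min_m|q_m|$, with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[3/2,\infty)$. Until the proof of Theorem \ref{main}, we assume that the solution is smooth on $[1,T_*]$, where $T_*\ge4$, and that
\begin{equation}\label{B1}\tag{B$_1$}
|Z^3u|\le M/t,\qquad 1\le t\le T_*,
\end{equation}
\begin{equation}\label{B2}\tag{B$_2$}
\big\|\one\chi_{\rm off}|u|^2\big\|_{\cP(T)}\le M^2T^{-2\theta},\qquad 2\le T\le T_* .
\end{equation}

Functions known up to a time $T$ will be extended by a higher order reflection along rays:
\[
\cE_Tf(X)=\sum_{i=1}^{N+1}b_i\,f\big((T/t)^{i+1}X\big)\quad(t>T),\qquad \sum_ib_i(-i)^l=1\quad(0\le l\le N),
\]
followed by a smooth cutoff to $t\le2^{1/(N+1)}T$. The extension is of class $C^N$ and uses only times in $[T/2,T]$. Its $Z$ derivatives at $X$ are bounded by those of $f$ at finitely many points $\lambda X$ with $\lambda\sim1$. So it preserves, up to constants, pointwise bounds, $L^2$ bounds and integrals with the weights $\jb{\zeta\cdot X}^{-j}$.

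\subsection{Derivatives of high order}

\begin{lemma}\label{lemenergy}
$|Z^{N-4}(u,F,H)|\lesssim\ep t^2$.
\end{lemma}

\begin{proof}
The Moser inequalities for products and compositions hold with $Z$ in place of $\pa$, uniformly in $T\ge4$. The norms are taken over $T/2\le t\le T$ on the left and over $T/4\le t\le T$ on the right. To see this, apply the usual inequalities on the half-space $\R\times\cD$ to $(\cE_Tf)(e^\lambda X)$, cut off to $|\lambda|\le2$ and $e^\lambda t\ge T/4$; the derivative $\pa_\lambda$ acts as $S$. The same holds on $\Sigma$ for $\Zt$. Define
\[
\mathsf E(T)=\sup_{2\le T'\le T}T'^{-1/2}\|Z^Nu\|_{L^2(\cD\cap\{1\le t\le T'\})}+\|\Zt^Nu\|_{L^2(\Sigma\cap\{1\le t\le T\})}.
\]
By Theorem \ref{local}, $\mathsf E(4)\lesssim\ep$.

The state $\su$ solves a homogeneous quasilinear first order system in $\cD$, with a boundary condition $\mathcal B(\su,\pa\varphi)=0$. Apply a product $\Zt^N$ to both. Let $\su'$ be the resulting derivative of $\su$, and let $w',\varphi'$ be those of $w,\varphi$, with $S$ replaced by $S-1$. Then $(\su',\varphi')$ solves the linearized problem of Appendix \ref{app}, with commutators as data. By the Moser inequalities and \eqref{B1}, their $L^2$ norms on $T/2\le t\le T$ are $O(MT^{-1/2}\mathsf E(T))$ in $\cD$ and $O(M\mathsf E(T))$ on $\Sigma$.

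Let $K\ge2$ and $4\le T\le T_1\le\min(KT,T_*)$. Choose $t_0\in[T/2,T]$ at which the $L^2$ norms of $Z^Nu$ and $Z^N\su$ are $O(\mathsf E(T))$. Since $\varphi'=-\ell\cdot w'$ and $w'$ is supported in $\cK$, the trace inequality gives
\[
\|\varphi'(t_0)\|_{\dot H^{1/2}}+T^{-1/2}\|\varphi'(t_0)\|_{L^2}\lesssim \mathsf E(T).
\]
Rescale space-time by the factor $KT$. The interval $[t_0,T_1]$ then has length at most one, and $(\su,\pa\varphi)$ has Lipschitz constant $O(KM)$. So \eqref{L2} applies if $KM$ is small, and it bounds the tangential derivatives. Normal derivatives are recovered from the equation, because $\Sigma$ is noncharacteristic. The outcome is
\[
\mathsf E(T_1)\le C_0\mathsf E(T)+C_KM\,\mathsf E(T_1),
\]
with $C_0\geq1$ independent of $K$. Take $K=2C_0$, and then $M$ small. Iteration gives $\mathsf E(T)\lesssim\ep T$. The lemma follows from the Moser and Sobolev inequalities.
\end{proof}

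By this lemma, all the decay estimates below are trivial for bounded times, so we assume that $t$ is large when proving them. The lemma also makes a loss of derivatives almost harmless. Fix $\phi\in C_c^\infty(\{t>0,\ z<0,\ |X|<1\})$ with integral one and with vanishing moments of orders $1,\dots,N$. Convolution with such a one-sided kernel (cf.\ \cite{Ry}) uses only earlier points of $\cD$. At times $t\sim T$ we put $\Lambda=T^\delta$, rounded to a power of two.

\begin{lemma}\label{lemfd}
Suppose that $|Z^{\lfloor N/2\rfloor}f|\lesssim\ep t^{10}$. On $T/2\le t\le T$, up to an error $O(\ep T^{-100})$, each $Z^jf(X)$ equals $\phi_\Lambda*Z^jf(X)$. Up to such an error it also equals a sum of boundedly many terms
\[
b_i\,f(\lambda_i(X+X_i)),\qquad |b_i|\lessapprox1,\quad 0\le1-\lambda_i\lesssim\Lambda^{-1},\quad |X_i|\lesssim\Lambda^{-1},\quad X_i\in\{t\le0,\ z\ge0\},
\]
where $b_i,\lambda_i,X_i$ do not depend on $X$.
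\end{lemma}

\begin{proof}
The first claim is Taylor's formula. For the second, $Z^jf(X)$ is a fixed combination of derivatives of $(\lambda,X')\mapsto f(\lambda(X+X'))$ at $(1,0)$. Replace them by one-sided difference quotients with step $1/\Lambda$ which are exact on polynomials of degree less than $\lfloor N/2\rfloor$.
\end{proof}

Thus a pointwise bound for $f$ passes to $Z^jf$ on a slightly smaller region, at the price of a factor $T^{C\delta}$. The same holds for bounds on hyperplanes, since the maps in the lemma are affine. From \eqref{B1} and \eqref{B2} we obtain
\begin{equation}\label{mod}
|Z^ju|\lessapprox M/t,\qquad \big\|\one\,1_{\{\min|q_m|\ge2t^\beta\}}|Z^ju|^2\big\|_{\cP(T)}\lessapprox M^2T^{-2\theta}.
\end{equation}
Together with \eqref{slab}, this gives
\begin{equation}\label{crude}
|Z^j(F,H)|\lessapprox M^2t^{-2},\qquad \|\one Z^jF\|_{\cP(T)}\lessapprox M^2T^\beta .
\end{equation}

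\subsection{Decay at the front}\label{secconv}

We adopt two conventions. First, $w$ and $\varphi$ are multiplied by a smooth function of $t$ which vanishes near $t=1$ and equals one for $t\ge2$. This changes $F$ and $H$ by $O(\ep)$, and only for $t\le2$. Second, each source is extended beyond $T_*$ by $\cE_{T_*}$. We then define $\varphi$ and the traces $Z^ju|_\Sigma$ for all times by \eqref{front} and Lemma \ref{lemid}(c). By causality, they are supported in $\cK$ and are unchanged for $t\le T_*$.

\begin{lemma}\label{lemtrace}
With $c_0=1/50$, there holds
\begin{equation}\label{tracedecay}
|\Zt^j\pa\varphi|+|Z^ju|\lesssim\ep t^{-1-c_0}\quad\text{on }\Sigma .
\end{equation}
Moreover, $|\phi_\lambda*Z^ju|\lesssim\ep\lambda^{3/4}t^{-1+3\beta}$ in $\cD$, for $t^{-1/2}\le\lambda\le\Lambda$.
\end{lemma}

\begin{proof}
At time $T$ only the pieces $\chi_R(\one F+H\dS)$ with $R\lesssim T$ matter, so we drop the others. Let $f$ be the Fourier transform of $\Zt^j\pa\varphi$. By homogeneity, $f$ is given by \eqref{front} with tangential derivatives of the sources in place of $G$. For real $\eta$ we have $|\Re\zeta(\eta)|\gtrsim|\eta|$. So \eqref{slab}, \eqref{ibp} and \eqref{crude} show that $f$ and two radial derivatives are
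\[
O\big(\ep T^{2\beta}|\eta|^{-1}\jb\eta^{-10}\big).
\]
In the same way, $[\chi_R\one Z^jF]+[\chi_RZ^ju\,\dS]\lesssim\ep R^{2\beta}$. The last assertion now follows from Lemmas \ref{lemid}(b) and \ref{lemrad}(a).

To prove \eqref{tracedecay}, let $\vartheta=T^{-1/20}$. Let $b(\eta)$ be a smooth function of $(|\eta'|^2-\eta_0^2)/\vartheta^2$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. After a rotation, the point under consideration is $Y=Y_0(1,\mathsf v,0)$, with $0\le\mathsf v\le1$ and $Y_0\sim T$. Put $\varsigma=\eta_0+\mathsf v\eta_1$. On the support of $1-b$ we have $\eta_2^2\lesssim\vartheta^2+|\varsigma||\eta|$. So either $|\varsigma|\ge\vartheta^2$ or $|\eta_2|\lesssim\vartheta\jb{\eta'}$. By \eqref{ibp}, the contribution of $(1-b)f$ is at most
\[
C\ep T^{2\beta}\int_{\operatorname{supp}(1-b)}\jb{T\varsigma}^{-2}|\eta'|^{-1}\jb{\eta'}^{-10}\,d\varsigma\,d\eta'\lesssim\ep T^{2\beta}\big(T^{-2}\vartheta^{-2}+T^{-1}\vartheta^{1/2}\big).
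\]

On the support of $b$ the mode is evanescent, with $k=-\ii|k|$ and $|k|\ge\vartheta$. Each derivative of the symbol $b\,\mathsf m\,e^{-|k|n}\jb\eta^{-20}$ costs at most $\jb\eta\vartheta^{-2}$, provided we keep only half of the exponent. Hence its kernel is $O(\vartheta^{-12}\jb Y^{-6}e^{-\vartheta n/2})$. It acts on $(1-\Delta_Y)^{10}$ of the sources, which is $\lessapprox\ep t^{-2}$. The contribution of $bf$ is therefore $\lessapprox\ep\vartheta^{-13}T^{-2}$. Both contributions are $O(\ep T^{-1-c_0})$. Lemma \ref{lemid}(c) completes the proof.
\end{proof}

\section{The solution near the characteristic cones}\label{seccones}

\subsection{Polarization}

Near the cone $q_m=0$ let $\zeta_m=dq_m$. Let $\pi_m$ be the orthogonal projection onto the space $\{b\otimes\zeta_m:\ b\in\ker L(\zeta_m)\}$.

\begin{lemma}\label{lempol}
There is an absolute $c_1>0$ such that, in $\cD\cap\{|q_m|\le t^{c_1}\}$,
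\begin{gather}
|Z^j(u-\pi_mu)|+|Z^j(\pa u-\zeta_m\otimes\pa_tu)|\lessapprox Mt^{-1-c_1},\label{pol}\\
\big|Z^j\big(F-\tfrac12h'''(J^+)\sD(p^2)\big)\big|\lessapprox M^2t^{-2-c_1}.\label{nullgain}
\end{gather}
For $m=1$ the last bound holds for $Z^jF$ itself. Moreover, $|Z^ju|\lessapprox Mt^{-1-c_1}$ where $|q_2|,z\le t^{c_1}$.
\end{lemma}

\begin{proof}
Let $\varrho=T^{c_0/5}$, and take $X_0=(T,x_0)\in\overline\cD$ with $|q_m(X_0)|\le\varrho$. In this proof $O(a)$ stands for a quantity which is $\lessapprox aM/T$. With $\Omega=\sD\times w$, we have
\begin{equation}\label{divcurl}
\Box_2p=\sD\cdot F,\quad \Box_1\Omega=\sD\times F,\quad \Box_1w=F+h''(J^+)\sD p,\quad \Box_2w=F+h''(J^+)\sD\times\Omega .
\end{equation}
Let $e=x_0/r_m(x_0)$. At time $T$ we have $S=T(\pa_t+e\cdot\nabla)+(x-Te)\cdot\nabla$. So, on the ball $|x-x_0|\lesssim\varrho$, \eqref{mod} gives $(\pa_t+e\cdot\nabla)\pa^ju=O(\varrho/T)$. Up to such errors, $-\Box_i$ acts there as $\kappa_i(\nabla)-(e\cdot\nabla)^2$. For $i=m$ this is a Laplacian $\Delta_\perp$ in the plane tangent to the sphere $r_m=\text{const}$ at $x_0$. For $i=2$ and $m=1$ it is elliptic in $\R^3$.

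Let $m=1$. The ball then lies in $\cD$. Apply the interior gradient estimate to the first equation of \eqref{divcurl} and to its derivatives. This gives $\pa p,\pa^2p=O(\varrho^{-1})$ on half the ball. By the third equation, $\Delta_\perp u=O(\varrho^{-1})$. The gradient estimate on a disc of radius $\varrho^{1/2}$ gives $\nabla_\perp u(X_0)=O(\varrho^{-1/2})$.

Let $m=2$. Then $\Box_1(\one\Omega)$ is the sum of $\one\sD\times F$ and of single and double layers on $\Sigma$. By \eqref{tracedecay}, their densities are $O(T^{-c_0})$. The backward shear cone from a point of the ball leaves $\cK$ within a distance $C\varrho$. Convolve with $\phi_\Lambda$ and use Kirchhoff's formula and Lemma \ref{lemfd}. This gives $\Omega=O(\varrho^2T^{-c_0})=O(\varrho^{-3})$, and the same for its derivatives. By the fourth equation, $\Delta_\perp u=O(\varrho^{-3})$.

Consider the part lying in $\cD$ of the tangent disc of radius $\varrho$. By the maximum principle, $u$ differs there by $O(\varrho^{-1})$ from a bounded harmonic function which vanishes on $\Sigma$. That function extends to the whole disc by reflection. So $u(T,x)-u(X_0)=O(\jb{x-x_0}/\varrho)$ within half the radius. Since second derivatives are $O(1)$, we find again $\nabla_\perp u(X_0)=O(\varrho^{-1/2})$. Also, the sphere meets the front transversally, so $u(X_0)=O(\varrho^{-1/2})$ if $z(X_0)\le\varrho^{1/2}$.

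In both cases $\pa u=\zeta_m\otimes\pa_tu+O(\varrho^{-1/2})$. By the symmetry of second derivatives, $\pa^2w=w_{tt}\otimes\zeta_m\otimes\zeta_m+O(\varrho^{-1/2})$. The smallness of $\pa p$, respectively of $\pa\Omega$, places $w_{tt}$ within $O(\varrho^{-1/2})$ of $\ker L(\zeta_m)$. Thus $(1-\pi_m)\pa u=O(\varrho^{-1/2})$. Now let $|q_m(X_0)|\le\varrho/2$, freeze $\pi_m$ at $X_0$, and compare $u$ with $\phi_\lambda*u$ for $\lambda=\varrho^{-1/4}$. Lemma \ref{lemtrace} gives
\[
(1-\pi_m)u(X_0)=O(\varrho^{-1/4}+\varrho^{-3/16}T^{3\beta}).
\]
This proves \eqref{pol} for $j=0$, with $c_1=1/2000$. Lemma \ref{lemnull} gives \eqref{nullgain}. For $m=1$ the function $p$ vanishes on the range of $\pi_1$, so $\sD(p^2)$ is small as well. Lemma \ref{lemfd} gives the bounds for the derivatives.
\end{proof}

\subsection{Absence of diffraction}

Use spatial coordinates in which $r=r_2$ is the Euclidean norm and $\cD=\{x_1>s't\}$. Then $-1<s'<0$. Write $x=r\omega$ and $q=t-r$. For $0\le q\le t$, the point $(t,x)$ lies in $\overline\cD$ whenever $\omega$ belongs to the \emph{cap} $\{\omega_1\ge s'\}$. The other points of $\cD\cap\cK$, and those on the edge of the cap, have $z\lesssim q$. On the cap define
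\[
\Psi(t,q,\omega)=rp,\qquad \Gamma(\omega)=\tfrac12h'''(J^+)|\sD q_2|^2 .
\]
The function $\Psi$ extends smoothly by zero to $q<0$. When acting on $\Psi$, the derivative $\pa_t$ is taken at fixed $q$, so that $S=t\pa_t+q\pa_q$.

\begin{lemma}\label{lemburg}
There are absolute $c_2>c_3>0$ such that, for $q\le4t^\beta$:
\begin{itemize}
\item[(a)] $|Z^jp|\lessapprox Mt^{-1-c_2}$ if $0\le z\le4t^{1/2+c_2}$;
\item[(b)] on the cap, $t\pa_t\Psi-\Gamma\Psi\pa_q\Psi$ and its moderate derivatives in $S$ and $\pa_q$ are $O(Mt^{-c_3})$.
\end{itemize}
\end{lemma}

\begin{proof}
We write $O_*$ for bounds which may contain a factor $T^{C\beta}$, with $C$ absolute. Let $\gamma=c_1/40$, and consider $T^{1-\gamma}\le t\le T$ and $q\le2T^{3\beta}$. By \eqref{mod}, the moderate derivatives of $\Psi$ in $t\pa_t$ and $\pa_q$ are $O_*(M)$. We have $r\Box_2p=(\pa_t+2\pa_q)\pa_t\Psi-r^{-2}\Delta_\omega\Psi$. So Lemma \ref{lempol} yields an equation of Zabolotskaya--Khokhlov type \cite{ZK},
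\begin{equation}\label{ZK}
2t\pa_t\pa_q\Psi=t^{-1}\Delta_\omega\Psi+\Gamma\pa_q^2(\Psi^2)+O_*(MT^{-c_1/2}),
\end{equation}
and $\Psi=O_*(MT^{-c_1/2})$ on the edge of the cap. Both statements may be differentiated in $t\pa_t$ and $\pa_q$. In particular $\Delta_\omega\Psi=O_*(Mt)$, which still allows $\Psi$ to vary over angles $t^{-1/2}$. We shall exclude this by proving that, with $c_2=\gamma/8$,
\begin{equation}\label{slow}
|\Psi(T,q,\omega)-\Psi(T,q,\omega_0)|\lesssim MT^{-c_2}\quad\text{if }q\le T^{2\beta},\ \ |\omega-\omega_0|\lesssim T^{-1/2+c_2}.
\end{equation}

\emph{Step 1: rescaling.} Project the sphere stereographically from the point of the edge farthest from $\omega_0$, so that the cap becomes a half-plane. Center the coordinate $\sy\in\R^2$ at $\omega_0$, and scale it so that $\Delta_\omega=T(1+O(T^{-1/2}|\sy|))\Delta$. In Steps 1 and 2, $\Delta$ and $\nabla$ act on $\sy$, and $|\sy|\le2T^\gamma$. Put $\bar t=t/T$ and $\bar t_0=T^{-\gamma}$.

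Subtract from $\Psi/M$ the Poisson integral of its values on the edge, restricted to $|\sy|\le2T^\gamma$. By the maximum principle this changes $\Psi/M$ by $O_*(T^{-c_1/2})$. Let $P$ be the odd extension of the difference across the edge, and let $\mathfrak s=\pm1$ on the two sides. Then
\begin{gather}
2\bar t\pa_{\bar t}P=\bar t^{-1}\pa_q^{-1}\Delta P+\Gamma_0\,\mathfrak s\,\pa_q(P^2)+O_*(T^{-c_1/2}),\qquad \Gamma_0=M\Gamma(\omega_0),\label{P1}\\
|\pa_q^iP|\lesssim1\quad(i\le3),\qquad \pa_q^j\Delta P=O_*(\bar t).\label{P2}
\end{gather}
Here $\pa_q^{-1}=\int_0^q$. The first bound in \eqref{P2} comes from \eqref{B1} and contains no power of $T$. By elliptic regularity, $P$ and $\pa_qP$ are $O_*(1)$ in $C^{1,1/2}_\sy$.

Let $\mathcal J$ be a mollifier in $\sy$ at scale $T^{-c_1/10}$, and put $\tilde P=\mathcal JP$ and $Q=\Delta\tilde P$. Since $P$ vanishes on the edge, $\Delta(\mathfrak sP^2)=2\mathfrak sP\Delta P+2\mathfrak s|\nabla P|^2$, and $\mathfrak sP$ is Lipschitz. Applying $\mathcal J\Delta$ to \eqref{P1}, we obtain
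\begin{equation}\label{Q}
2\bar t\pa_{\bar t}Q=\bar t^{-1}\pa_q^{-1}\Delta Q+2\Gamma_0\pa_q(\mathfrak sPQ)+2\Gamma_0\mathcal J\big(\mathfrak s\,\pa_q|\nabla\tilde P|^2\big)+O_*(T^{-2\gamma}).
\end{equation}

\emph{Step 2: a localized energy estimate.} Put $b=T^{2\beta}$ and $l=(b/\bar t_0)^{1/2}$. Let $\|\cdot\|_2$ and $\|\cdot\|_4$ be the Lebesgue norms on $q\ge-1$ for the weight $\mathfrak m=\exp(-q/b-\jb{\sy/l})$. Note that $l^{-2}\|1\|_2\sim\bar t_0^{1/2}$. We cut $P$ off at $|\sy|\sim T^\gamma$ and at $q\sim T^{3\beta}$. The errors are polynomially bounded and lie where $\mathfrak m$ is smaller than any power of $T$, so they are negligible.

With $\Theta=\pa_q^{-1}Q$, integration by parts gives
\[
\int\mathfrak m\,Q\,\Delta\Theta=-\int Q\,\nabla\mathfrak m\cdot\nabla\Theta-\frac1{2b}\|\nabla\Theta\|_2^2\le\frac{\bar t_0}2\|Q\|_2^2 .
\]
By \eqref{P2}, it also gives $|\int\mathfrak m\,Q\,\pa_q(\mathfrak sPQ)|\lesssim\|Q\|_2^2$. For the third term on the right of \eqref{Q}, we use
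\[
\|\nabla f\|_4^2\lesssim\|f\|_\infty\big(\|\Delta f\|_2+\bar t_0^{1/2}\|f\|_\infty\big),
\]
which follows by integration by parts in $\sy$, since $|\nabla\mathfrak m|\le\mathfrak m/l$. Decompose $\tilde P=\sum_{i\ge0}\tilde P_i$ by convolution in $q$ with compactly supported kernels at scales $2^{-i}$, having three vanishing moments for $i\geq1$. For $f=\tilde P_i$ or $f=\pa_q\tilde P_i$, we have $\|f\|_\infty\lesssim2^{-2i}$ by \eqref{P2}, and $\|\Delta f\|_2\lesssim2^i\|Q\|_2$. Summing over $i$,
\begin{equation}\label{GN}
\|\nabla\tilde P\|_4^2+\|\pa_q\nabla\tilde P\|_4^2\lesssim\|Q\|_2+\bar t_0^{1/2}.
\end{equation}
Altogether,
\[
\bar t\frac d{d\bar t}\|Q\|_2\le C\Big(\frac{\bar t_0}{\bar t}+M\Big)\|Q\|_2+O_*(\bar t_0^{1/2}).
\]
At $\bar t=\bar t_0$, \eqref{P2} gives $\|Q\|_2=O_*(\bar t_0\|1\|_2)=O_*(\bar t_0^{1/2})$. Since $M$ is small, Gronwall's inequality gives the same bound at $\bar t=1$. By \eqref{GN} and the Sobolev inequality in $q$, the $L^4$ norm of $\nabla\tilde P$ on $|\sy|\le l$ is $O_*(T^{-\gamma/4})$ for every $q\le b$. Morrey's inequality bounds the oscillation of $\tilde P$ on $|\sy|\lesssim T^{\gamma/8}$ by $O_*(T^{-3\gamma/16})$. On the cap, $\tilde P-\Psi/M=O_*(T^{-c_1/10})$. This proves \eqref{slow}.

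\emph{Step 3: conclusion.} A point of the cap with $z\lesssim T^{1/2+c_2}$ lies within an angle $O(T^{-1/2+c_2})$ of the edge. So (a) follows from \eqref{slow}, the last assertion of Lemma \ref{lempol}, and Lemma \ref{lemfd}. For (b), integrate \eqref{ZK} in $q$:
\[
2(t\pa_t\Psi-\Gamma\Psi\pa_q\Psi)=t^{-1}\Delta_\omega\pa_q^{-1}\Psi+O_*(MT^{-c_1/2}).
\]
At $t=T$, average this against a smooth bump of angular radius $T^{-1/2+c_2}$, supported in the cap at a comparable distance from $\omega_0$. After two integrations by parts, the right side is $O_*(MT^{-2c_2})$. By Lemma \ref{lemfd} in the variables $(t,q)$, the estimate \eqref{slow} may be differentiated in $S$ and $\pa_q$. Hence the average of the left side differs from its value at $\omega_0$ by $O_*(MT^{-c_2})$. The same argument applies to the derivatives, and (b) follows with $c_3=c_2/2$.
\end{proof}

\section{Stability results}\label{secstab}

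\subsection{Splitting of the source}

Let $\chi$ be smooth, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. With a large constant $t_1$, define
\[
g=\tfrac12h'''(J^+)\,p^2\,\chi(q_2t^{-\beta})\,\big(1-\chi(zt^{-1/2-c_2})\big)\,\big(1-\chi(t/t_1)\big),\qquad F'=F-\sD g .
\]
We extend $g$ and $F'$ separately beyond $T_*$. Let $\psi$ be the retarded solution of $\Box_2\psi=g$ in $\R^4$, and put $u^\circ=\pa\sD\psi$. We have $L\sD\psi=\sD g$, and $g$ vanishes near $\Sigma$. So Lemma \ref{lemid}(b) shows that, for $t\le T_*$,
\begin{equation}\label{decomp}
\one Z^ju=Z^ju^\circ+\sum_R\pa E*G_R ,
\end{equation}
where $G_R$ stands for constant-coefficient combinations of $\chi_R\one Z^jF'$ and $\chi_RZ^ju\,\dS$.

\begin{lemma}\label{lemsplit}
There holds $|Z^jF'|\lessapprox\ep t^{-2-c_2}$ where $\min_m|q_m|\le2t^\beta$. Moreover,
\[
\|\one Z^jF'\|_{\cP(T)}\lessapprox\ep T^{-2\theta},\qquad |Z^ju^\circ|\lessapprox M^2t^{-1+\beta}\jb{q_2}^{-2}.
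\]
\end{lemma}

\begin{proof}
The first claim follows from Lemmas \ref{lempol} and \ref{lemburg}(a). The second then follows from \eqref{slab} and \eqref{mod}.

Next, $Z^jg$ is $\lessapprox M^2t^{-2}$ and is supported in $0\le q_2\lesssim t^\beta$. The fundamental solution of $\Box_2$ is positive, so the formula for radial waves gives
\[
|Z^j\psi|\lesssim\frac{M^2}r\int_{t-r}^{t+r}\jb\varsigma^{-1+\beta+C\delta}\,d\varsigma\lessapprox M^2t^{-1+\beta}.
\]
This suffices where $q_2\le2$. If $q_2(X)\ge2$, let $\mathcal L$ be the composition of a Lorentz boost for $\Box_2$ and a dilation which maps $(1,0)$ to $X$. Then $\|\mathcal L\|\lesssim t$ and $\|\mathcal L^{-1}\|\lesssim1/q_2$. A fixed small ball about $(1,0)$ is mapped between $X/2$ and $2X$ in the causal order, so $t$ and $q_2$ keep their size on its image. On this ball $\tilde\psi=(Z^j\psi)\circ\mathcal L$ satisfies
\[
|\tilde\psi|+|S^2\tilde\psi|+|\Box_2\tilde\psi|\lessapprox M^2t^{-1+\beta},
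\]
because $t^2-r^2\lesssim t^{1+\beta}$ on the support of $g$. The gradients of these three functions are larger by at most a factor $t$. So their $C^\delta$ norms are also $\lessapprox M^2t^{-1+\beta}$. The operator $2S^2-\Box_2$ is elliptic near $(1,0)$, and the Schauder estimate bounds $\pa^2\tilde\psi(1,0)$ by the same quantity. Returning to $X$ gains the factor $q_2^{-2}$.
\end{proof}

\subsection{The response of the front}

The exponent $2\theta$ has to pass from the sources to the trace with almost no loss. The multiplier in \eqref{front} is only H\"older continuous of order $1/2$ at glancing frequencies, which by itself would halve the exponent. We avoid this loss because the sources are much smaller at those frequencies.

\begin{lemma}\label{lemresp}
With $\theta'=2\theta(1-\beta/20)$, there holds $[S^iG_R]\lesssim\ep R^{-\theta'}$ for $i\le3$.
\end{lemma}

\begin{proof}
For $\chi_R\one Z^jF'$ this follows from \eqref{slab}, \eqref{ibp} and Lemma \ref{lemsplit}. By \eqref{tracedecay}, $Z^j(F,H)=O(\ep t^{-2-2c_0})$ on $\Sigma$, so these terms are harmless too. In view of Lemma \ref{lemid}(c), it remains to prove that $[\chi_T\Zt^j\pa\varphi\,\dS]\lesssim\ep T^{-\theta'}$.

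\emph{Step 1: geometry.} For real $\eta\neq0$ let $d=||\eta_0|-|\eta'||\sim|k|^2/|\eta|$ and $\zeta=\zeta(\eta)$. On $\cK\cap\overline\cD\cap\{t\sim R\}$ we claim that
\begin{equation}\label{geom}
|k|n\le|\zeta\cdot X|,\qquad |\eta|q_2\lesssim|\zeta\cdot X|+Rd,\qquad |\eta|n^2\lesssim R\,|\zeta\cdot X| .
\end{equation}
By symmetry let $\eta_0\ge0$, and note that $Y_0-|Y'|\sim q_2+n^2/R$. If $k$ is real, then $\zeta\cdot X\ge\eta_0(Y_0-|Y'|)+kn$, and all three bounds follow. If $k$ is imaginary, then $|\Im\zeta\cdot X|=|k|n$ and $\Re\zeta\cdot X\ge|\eta'|(Y_0-|Y'|)-dY_0$. This gives the first two bounds. The third follows from the real part if $|k|\ll|\eta|n/R$, and from the imaginary part otherwise.

\emph{Step 2: dyadic pieces.} Let $f_R(\eta)$ be the contribution of the source $\chi_R(\one F'+H\dS)+\sD(\chi_Rg)$ to the Fourier transform of $\Zt^j\pa\varphi$. We claim that
\begin{align}
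|f_R|+(R+d^{-1})^{-1}|\nabla f_R|&\lesssim\ep R^{-2\theta+C\delta}|\eta|^{-1},\label{f1}\\
|f_R|&\lesssim\ep R^{-\beta}(|\eta|^{-1}+|\eta|^{-2})\qquad\text{if }d\le2/R.\label{f2}
\end{align}
Apply \eqref{ibp} with $j=4$. Two powers of $\jb{\zeta\cdot X}$ are used in \eqref{slab}, and two are spare. For $F'$ and $H$ this gives the bound on $|f_R|$ in \eqref{f1}. On the support of $\chi_Rg$, the third bound in \eqref{geom} gives $|\zeta|\lesssim R^{-2c_2}|\zeta\cdot X|$. So, using one spare power, the term $\sD(\chi_Rg)$ contributes $O(\ep R^{2\beta-2c_2}/|\eta|)$. A derivative in $\eta$ produces a factor bounded by a constant times
\[
|k|^{-1}+|Y|+n|\eta|/|k|\lesssim R+\jb{\zeta\cdot X}/d ,
\]
by the first bound in \eqref{geom}. This uses the other spare power and proves \eqref{f1}.

For \eqref{f2}, the contributions of $H$, of $g$, and of $F'$ on $q_2\le t^\beta$ are already $O(\ep R^{-\beta}/|\eta|)$. On $q_2\ge t^\beta$, the second bound in \eqref{geom} gives $\jb{\zeta\cdot X}^{-1}\lesssim R^{-\beta}/|\eta|$. This proves \eqref{f2}.

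\emph{Step 3: localization in time.} On $\cK\cap\Sigma$ we can write $\chi_T=b(Y/T)$, with $b\in C_c^\infty$ and $b(0)=0$. Up to a constant, the transform to be estimated is
\[
\sum_R\int T^3\hat b(T\upsilon)\big(f_R(\eta-\upsilon)-f_R(\eta)\big)\,d\upsilon .
\]
By \eqref{f1} it is $O(\ep/|\eta|)$. In view of the weight in $[\,\cdot\,]$, this suffices unless $T^{-8\theta}\le|\eta|\le T^{8\theta}$, which we now assume. Since $\hat b$ decreases rapidly, we may also assume that $|\upsilon|\le T^{-1+\theta}$. There are three ranges of $R$.

The terms with $R\ge T^{1-\beta/30}$ sum to $O(\ep T^{-\theta'}/|\eta|)$, by \eqref{f1} and $\delta\ll\beta\theta$.

If $T^{1/8}\le R\le T^{1-\beta/30}$, then $|\upsilon|\ll1/R$. Use the gradient bound in \eqref{f1} when $d(\eta)\ge1/R$, and \eqref{f2} otherwise. In both cases the difference is $O(\ep T^{-\beta/30+C\theta})$.

If $R\le T^{1/8}$, use $|k(\eta-\upsilon)-k(\eta)|\lesssim(|\eta||\upsilon|)^{1/2}$ and the fact that the source has mass $O(\ep R^2)$. The difference is $O(\ep R^3|\upsilon|^{1/2}T^{C\theta})=O(\ep T^{-1/9})$.

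Since $\theta\ll\beta$, the lemma follows.
\end{proof}

\subsection{The main theorem}

\begin{proposition}\label{propclose}
Under \eqref{B1} and \eqref{B2}, there holds
\begin{gather}
\big\|\one\chi_{\rm off}|u|^2\big\|_{\cP(T)}\lesssim\ep^2T^{-2\theta},\label{C2}\\
t|Z^3u|\lesssim\ep+M\ep^{c_3}+|h'''(J^+)|M^2\log t.\label{C1}
\end{gather}
\end{proposition}

\begin{proof}
To prove \eqref{C2}, replace $u$ by $\phi_\Lambda*u$ and use \eqref{decomp} and Lemma \ref{lemresp}. We estimate the squares of three parts. By Lemma \ref{lemsplit} and \eqref{slab}, applied on dyadic shells in $q_2$, the part $u^\circ$ contributes $\lessapprox\ep^2T^{-\beta}$. By Lemma \ref{lemrad}(c), the terms with $R\le T^{1/2+\beta/16}$ sum to $\lessapprox\ep T^{-1+\beta/8}\sum_m\jb{q_m}^{-3/4}$. They contribute $\lessapprox\ep^2T^{-\beta/4}$. By Lemma \ref{lemrad}(b), the remaining terms contribute $\lessapprox\ep^2T^{-\theta'(1+\beta/8)}$. Since $\theta'(1+\beta/8)>2\theta(1+\beta/20)$, we obtain \eqref{C2}.

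For \eqref{C1} we cannot afford a power of $\Lambda$. By the moment conditions, $\phi_{2\lambda}-\phi_\lambda$ is a finite sum of terms $\lambda^{-4}\pa^4\tilde\phi_\lambda$, where the kernels $\tilde\phi$ are one-sided as well. So, in $\cD$,
\[
Z^3u=\phi_1*Z^3u+\sum_{1\le\lambda<\Lambda}\lambda^{-4}\,\tilde\phi_\lambda*\pa^4Z^3u+O(\ep T^{-100}),
\]
with $\lambda$ dyadic. Insert \eqref{decomp} in each term. The terms containing $u^\circ$ recombine to $\phi_\Lambda*Z^3u^\circ$. By Lemma \ref{lemrad}(a), the others are bounded by
\[
C\ep T^{-1}\sum_\lambda\lambda^{-1}\sum_RR^{-\theta'}\log(2+R)\lesssim\ep/T .
\]
In view of Lemma \ref{lemsplit} and $M^2\le\ep^{3/2}$, we conclude that
\begin{equation}\label{start}
t|Z^3u|\lesssim\ep\qquad\text{if }q_2\ge t^\beta\ \text{ or }\ t\le1/\ep .
\end{equation}

It remains to treat $0\le q_2\le t^\beta$ with $t\ge1/\ep$. Outside the cap, the last assertion of Lemma \ref{lempol} applies. On the cap, the range of $\pi_2$ is parametrized by $p$. So \eqref{pol} bounds $t|Z^3u|$ by $CM\ep^{c_3}$ plus a constant times the sum of the quantities $|\Psi'|$, where $\Psi'=S^i\pa_q^{i'}\Psi$ and $i+i'\le3$. The fields $S$ and $\pa_q$ commute with $t\pa_t$. Hence Lemma \ref{lemburg}(b) and \eqref{B1} give
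\[
|(t\pa_t-\Gamma\Psi\pa_q)\Psi'|\lesssim|h'''(J^+)|M^2+Mt^{-c_3}.
\]
Integrate backwards along the characteristic, at fixed $\omega$, until $q=t^\beta$ or $t=1/\ep$. There \eqref{start} gives $|\Psi'|\lesssim\ep$, and \eqref{C1} follows.
\end{proof}

\begin{theo}[long-time stability]\label{main}
Consider a material \eqref{W} in three space dimensions which satisfies \eqref{H1} and \eqref{H2}, and a uniformly stable planar Lax shock. There are an absolute integer $N$ and constants $\ep_0,c,C>0$, depending on the material, the shock and the ball in Definition \ref{defdata}, with the following properties.
\begin{itemize}
\item[(a)] Every disturbance of size $\ep\le\ep_0$ generates a solution of \eqref{elasto} on $1\le t\le\exp(c/\ep)$ which equals $y^-$ ahead of a smooth front $x_1=st+\varphi$ and is smooth up to the front behind it. It satisfies
\begin{equation}\label{decay}
|U-U^+|+|v-v^+|+|Z^3u|\le\frac{C\ep}t\quad\text{behind the front},\qquad |\varphi|+t|\pa\varphi|\le C\ep\,t^{-1/50}.
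\end{equation}
\item[(b)] If $h'''(J^+)=0$, the solution exists and satisfies \eqref{decay} for all $t\ge1$.
\item[(c)] If $h'''(J^+)\ne0$, there are $\ep_1,C_1>0$ such that, for every small $\ep$, some disturbance of size $\ep$ generates a solution which does not remain smooth with $t|Z^3u|\le\ep_1$ up to time $\exp(C_1/\ep)$.
\end{itemize}
\end{theo}

\begin{proof}
By Theorem \ref{local}, \eqref{B1} and \eqref{B2} hold for $T_*=4$ if $A$ is large. Fix $A$ large compared with the constants in Proposition \ref{propclose}, and then take $\ep_0$ small. The proposition improves both assumptions by a factor of two, as long as $|h'''(J^+)|M\log T_*$ is below a small constant. The quantities in \eqref{B1} and \eqref{B2} are continuous in time; for \eqref{B2} this is seen by a dilation. The solution can be continued while \eqref{B1} holds. So both assumptions hold up to time $\exp(c/\ep)$, and for all time if $h'''(J^+)=0$. The bound for $\pa\varphi$ is \eqref{tracedecay}. The bound for $\varphi$ follows by integration from outside $\cK$. This proves (a) and (b).

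For (c), let $\psi_0\ne0$ solve $\Box_2\psi_0=0$, with data at $t=1$ which are radial for $r_2$ and supported in a small ball behind the front. Let $X^c$ be the center of that ball. Take the disturbance given by the data of $\ep\sD\psi_0$, with $\psi_0$ normalized so that its size is $\ep$. Let $w^{\rm lin}$ be the solution of \eqref{ibvp} with $F=H=0$ and with the data of $\sD\psi_0$.

On $\Sigma\cap(X^c+\cK)$, the function $Y_0-n$ exceeds its value at $X^c$ by at least $2n(X^c)$. This function is nonnegative on $\cK$, and it is a positive multiple of $t-\omega^*\cdot x$ for some $\omega^*$ in the cap. So if the ball is small, Lemma \ref{lemfront} shows that the reflected wave $w^{\rm lin}-\sD\psi_0$ never overtakes the direct pulse in the direction $\omega^*$. Within this pulse, $\Psi^{\rm lin}(t,q,\omega^*)$ converges with its $q$ derivatives, as $t\to\infty$, to a nonzero compactly supported function of $q$. The derivative of that function takes both signs. Hence $\Gamma\pa_q\Psi^{\rm lin}(t,q^*,\omega^*)\ge c'>0$ for some $q^*$ and all large $t$.

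By the linear estimate \eqref{L2}, $w-\ep w^{\rm lin}$ and its moderate derivatives are $O(\ep^2)$ for $t\le2$. Afterwards its sources are $F$ and $H$, which obey \eqref{crude} with $M=A\ep$. So the proof of the last assertion of Lemma \ref{lemtrace}, together with Lemma \ref{lemfd}, gives $\pa_q\Psi=\ep\pa_q\Psi^{\rm lin}+O(\ep^2t^{4\beta}+\ep t^{-99})$ at $(t,q^*,\omega^*)$ for $t\le\exp(c/\ep)$. Since $\beta\ll c_3$, at the time $t_2=\ep^{-2/c_3}$ we have $\Gamma\pa_q\Psi\ge c'\ep/2$.

Now suppose that the solution is smooth, with $t|Z^3u|\le\ep_1:=A\ep_0$, up to a time $T_*>t_2$. Regard the disturbance as one of size $\ep_0$. Then \eqref{B1} holds with $M=\ep_1$, and \eqref{B2} follows from \eqref{C2} by continuity. So Lemma \ref{lemburg}(b) holds up to $T_*$. The characteristic through $(t_2,q^*,\omega^*)$ satisfies $q\lesssim\log t$. Along it, $\mathsf g=\Gamma\pa_q\Psi$ obeys
\[
\frac{d\mathsf g}{d\log t}=\mathsf g^2+O(t^{-c_3}).
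\]
The error term has integral $O(\ep^2)$ over $t\ge t_2$, while $\mathsf g(t_2)\ge c'\ep/2$. Comparison with the Riccati equation gives $\log(T_*/t_2)\lesssim1/\ep$, which proves (c).
\end{proof}

\begin{remark}\label{ahead}
By \eqref{Lax}, the shock is faster than every wave ahead of it. A compactly supported disturbance on that side is therefore overtaken by a time which does not depend on its size. If the solution is smooth and $O(\ep)$ in $H^{N+2}$ until then, which is a question of local theory, then Theorem \ref{main} applies from that time on. In particular, no null condition is needed at $U^-$.
\end{remark}

\subsection{Applications}

\subsubsection{The Blatz model}
Here $h''(J)$ is a positive multiple of $J^{-2}$, and every Lax shock is uniformly stable \cite[\S5.5]{PV}. Since $h'''<0$, we obtain the following.

\begin{proposition}
In the three-dimensional Blatz model, every planar Lax shock satisfies \eqref{decay} up to time $\exp(c/\ep)$, whatever its amplitude and its prestrain. This time scale is optimal in the sense of Theorem \ref{main}(c).
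\end{proposition}

The same holds for all the three-dimensional shocks shown to be uniformly stable in \cite{PV}, where $h'''<0$ is assumed.

\subsubsection{Globally stable shocks of every amplitude}

\begin{proposition}
Let $h''(J)=\mathsf k\exp(-(J-1)^3)$, with $\mathsf k>0$. For every $J^->1$, the states $U^+=I$ and $U^-=\operatorname{diag}(J^-,1,1)$ are joined by a uniformly stable Lax shock to which Theorem \ref{main}(b) applies.
\end{proposition}

\begin{proof}
We have $h'''(1)=0$, and \eqref{Lax} holds because $h''$ is strictly decreasing. Put $\mathsf c^2=\mu+\mathsf k$, and let $\rho=(s^2-\mu)J^--\mathsf k$ be the stability parameter of \cite{PV}. A computation gives $\sR=\alpha\operatorname{diag}(\mathsf c^2-s^2,-\rho,-\rho)$. Moreover,
\[
0<\rho+\mathsf c^2-s^2=h'(J^-)-h'(1)<\mathsf k\int_0^\infty e^{-x^3}dx<\mathsf c^2,
\]
so that $\rho<s^2$. At a zero of $\varDelta$ we may normalize $\xi_2^2+\xi_3^2=1$. Then $\xi_1^2=\rho/(\mathsf c^2-s^2)$ and $\tau^2=\mathsf c^2(1+\xi_1^2)>0$, so $\tau$ is real. The conditions $\Im(\tau+s\xi_1)\le0$ and $\Im\xi_1\le0$ force $\xi_1$ to be real. A real mode $\zeta(\eta)$ does not recede from the front, so its group velocity satisfies $-\mathsf c^2\xi_1/\tau\le s$. This gives $\xi_1^2\ge s^2/(\mathsf c^2-s^2)$, that is, $\rho\ge s^2$, a contradiction.
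\end{proof}

\section{Discussion}\label{secdisc}

For Hadamard materials in three dimensions, the uniform Lopatinski\u{\i} condition implies much more than the local persistence of a shock. Small disturbances decay at the same rate, and on the same time scale, as in a medium without a shock. Among uniformly stable shocks, those for which \eqref{decay} holds for all time and all small disturbances are exactly those with $h'''(J^+)=0$. The obstruction in the other case is the steepening of the outgoing longitudinal wave, and not the corrugation of the front.

Several questions remain. Theorem \ref{main}(c) shows that the solution leaves a fixed neighborhood of the shock in a weighted norm. We expect a secondary shock to form soon afterwards, but we have not proved this. The exponent $1/50$ has not been optimized. Weakly stable shocks lie outside the method, because the multiplier in \eqref{front} is then unbounded. For more general stored energies the two shear speeds cross, and both the local theory and Lemma \ref{lemrad} would have to be reconsidered.

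\appendix
\section{Local theory of shock fronts}\label{app}

We use the following results of Majda \cite{M1,M2}, in the form given by M\'etivier \cite[Sections 2--4]{Me1} (see also \cite[Chapter 12]{BS}). Consider a system of conservation laws, with flux Jacobians $A^i$, and a uniformly stable planar Lax shock. Assume that near the two end states the system is symmetrizable and has characteristics of constant multiplicity. Write $\su$ for the perturbation of the state, $\varphi$ for the displacement of the front, and $\mathcal B(\su,\pa\varphi)=0$ for the Rankine--Hugoniot conditions.

\begin{theo}\label{local}
\emph{(i)} Data of class $H^\infty$, compatible to all orders and uniformly close to the planar shock, generate a unique local shock front solution of class $H^\infty$. It can be continued as long as $(\su,\pa\varphi)$ stays uniformly small and bounded in the Lipschitz norm. If the data have size $\ep\ll1$ in $H^{N+2}$, with $N$ large, then on a given bounded time interval the solution exists, and $\su$ and its traces are $O(\ep)$ in $H^N$.

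\emph{(ii)} Suppose that $(\su,\pa\varphi)$ is uniformly small, with Lipschitz constant at most one, on an interval $[t_0,t_1]$ of length at most one. Then every smooth, compactly supported pair $(\su',\varphi')$ satisfies
\begin{equation}\label{L2}
\begin{aligned}
\sup_t\|\su'(t)\|_{L^2}+\|\su'\|_{L^2(\mathrm{front})}\lesssim{}&\|\su'(t_0)\|_{L^2}+\|\varphi'(t_0)\|_{H^{1/2}}\\
&+\Big\|\pa_t\su'+\sum_iA^i\pa_i\su'\Big\|_{L^2_{t,x}}+\|d\mathcal B(\su',\pa\varphi')\|_{L^2(\mathrm{front})},
\end{aligned}
\end{equation}
where $A^i$ and $d\mathcal B$ are evaluated on the solution.
\end{theo}

The estimate \eqref{L2} is unaffected by bi-Lipschitz changes of coordinates which preserve $t$. So it may be used in the hodograph coordinates of section \S\ref{secshock}.

We apply the theorem to the system $U_t=\nabla v$, $v_t=\Div\sigma(U)$, after two harmless modifications. First, we replace $h$ by $h-h'(J^+)J$. This does not change \eqref{elasto}, since $\Div\Cof\nabla y=0$ for Lipschitz $y$. It does not change $\sR$ either, since $\Cof$ is affine along rank-one lines. The Hessian of the energy at $U^+$ becomes $\mu|\dot U|^2+h''(J^+)(V:\dot U)^2$, which is positive definite. So the system is symmetrizable near $(U^+,v^+)$, and its multiplicities are constant \cite[\S2]{PV}. Second, the state ahead of the front is constant, so only the value of the flux at $(U^-,v^-)$ matters. We take the flux to be constant near that state. The shock remains an extreme Lax shock with the same Lopatinski\u{\i} determinant, and the state ahead of it remains constant. Finally, $U_t=\nabla v$ holds across the front, so integrating $v$ in time produces a Lipschitz motion $y$ with $\nabla y=U$.

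\begin{thebibliography}{99}

\bibitem{Ag} R. Agemi, \emph{Global existence of nonlinear elastic waves}, Invent. Math. 142 (2000), 225--250.

\bibitem{An} J. Anderson, \emph{Global stability for a nonlinear system of anisotropic wave equations}, arXiv:2104.11001.

\bibitem{BS} S. Benzoni-Gavage and D. Serre, \emph{Multidimensional Hyperbolic Partial Differential Equations}, Oxford University Press, 2007.

\bibitem{Co} A. Corli, \emph{Weak shock waves for second-order multi-dimensional systems}, Boll. Un. Mat. Ital. B (7) 7 (1993), 493--510.

\bibitem{DR} V. Duch\^ene and L. M. Rodrigues, \emph{Large-time asymptotic stability of Riemann shocks of scalar balance laws}, arXiv:1810.08481.

\bibitem{Dy} S. P. D'yakov, \emph{On the stability of shock waves}, Zh. Eksper. Teoret. Fiz. 27 (1954), 288--295.

\bibitem{Er} J. J. Erpenbeck, \emph{Stability of step shocks}, Phys. Fluids 5 (1962), 1181--1187.

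\bibitem{FMPV} H. Freist\"uhler, L. Morales, R. G. Plaza and F. Vallejo, \emph{Dynamical stability of planar phase boundaries for hyperelastic materials of Hadamard type}, arXiv:2606.28711.

\bibitem{GR} D. Ginsberg and I. Rodnianski, \emph{The stability of irrotational shocks and the Landau law of decay}, arXiv:2403.13568.

\bibitem{Go} P. Godin, \emph{Global shock waves in some domains for the isentropic irrotational potential flow equations}, Comm. Partial Differential Equations 22 (1997), 1929--1997.

\bibitem{Ho} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{HX} F. Huang and L. Xu, \emph{Nonlinear stability of planar shock waves for the Navier--Stokes--Fourier equations in $\R^3$}, arXiv:2611.11383.

\bibitem{J1} F. John, \emph{Formation of singularities in elastic waves}, Lecture Notes in Physics 195, Springer, 1984, 194--210.

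\bibitem{J2} F. John, \emph{Almost global existence of elastic waves of finite amplitude arising from small initial disturbances}, Comm. Pure Appl. Math. 41 (1988), 615--666.

\bibitem{KS} S. Klainerman and T. C. Sideris, \emph{On almost global existence for nonrelativistic wave equations in 3D}, Comm. Pure Appl. Math. 49 (1996), 307--321.

\bibitem{KW} S. Klainerman and X. Wang, \emph{Decay estimates of wave equations in un-isotropic media}, arXiv:2508.12049.

\bibitem{M1} A. Majda, \emph{The stability of multi-dimensional shock fronts}, Mem. Amer. Math. Soc. 41 (1983), no. 275.

\bibitem{M2} A. Majda, \emph{The existence of multi-dimensional shock fronts}, Mem. Amer. Math. Soc. 43 (1983), no. 281.

\bibitem{M3} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem{MT} A. Majda and E. Thomann, \emph{Multi-dimensional shock fronts for second order wave equations}, Comm. Partial Differential Equations 12 (1987), 777--828.

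\bibitem{Me1} G. M\'etivier, \emph{Stability of multidimensional shocks}, in Advances in the Theory of Shock Waves, Birkh\"auser, 2001, 25--103.

\bibitem{Me2} G. M\'etivier, \emph{On the $L^2$ well posedness of hyperbolic initial boundary value problems}, Ann. Inst. Fourier 67 (2017), 1809--1863.

\bibitem{MTT} A. Morando, Y. Trakhinin and P. Trebeschi, \emph{Structural stability of shock waves in 2D compressible elastodynamics}, arXiv:1903.08245.

\bibitem{PV} R. G. Plaza and F. Vallejo, \emph{Stability of classical shock fronts for compressible hyperelastic materials of Hadamard type}, Arch. Ration. Mech. Anal. 243 (2022), 943--1017; arXiv:2011.06140.

\bibitem{Ry} V. S. Rychkov, \emph{On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with respect to Lipschitz domains}, J. London Math. Soc. 60 (1999), 237--257.

\bibitem{Se} D. Serre, \emph{Asymptotic stability of scalar multi-D inviscid shock waves}, arXiv:2103.09615.

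\bibitem{ST} A. Shafeev and Y. Trakhinin, \emph{Three-dimensional structural stability of shock waves in elastodynamics}, arXiv:2506.23572.

\bibitem{Si} T. C. Sideris, \emph{Nonresonance and global existence of prestressed nonlinear elastic waves}, Ann. of Math. 151 (2000), 849--874.

\bibitem{ZK} E. A. Zabolotskaya and R. V. Khokhlov, \emph{Quasi-plane waves in the nonlinear acoustics of confined beams}, Soviet Phys. Acoust. 15 (1969), 35--40.

\bibitem{Zu} K. Zumbrun, \emph{Stability of large-amplitude shock waves of compressible Navier--Stokes equations}, in Handbook of Mathematical Fluid Dynamics, Vol. III, North-Holland, 2004, 311--533.

\end{thebibliography}

\end{document}
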